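% Claude. Autonomous unpublished manuscript
\documentstyle{amsppt}
\magnification1200
\NoRunningHeads
\def\CP{\Bbb C\Bbb P}
\def\ch{\operatorname{ch}}

\topmatter
\title
Homotopy spheres and smooth structures on projective manifolds
\endtitle

\abstract
We prove that in every complex dimension at least three there are
projective manifolds which are homeomorphic but not diffeomorphic. In
dimensions $4k+1\ge 5$ they can be simply connected and differ by a
homotopy sphere, which shows that Sullivan's classification of complete
intersections fails for weighted complete intersections.
\endabstract
\endtopmatter
\document

\head 1. Introduction
\endhead

This work grew out of the paper of Hajduk and Tralle \cite{12}, which takes
up a remark of Benson and Gordon \cite{3} on K\"ahler structures on exotic
tori. Their exotic tori are made from homotopy spheres with non-zero
$\hat a$-genus. Such tori are never K\"ahler, since a compact K\"ahler
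manifold homotopy equivalent to a torus is a complex torus \cite{5}. We ask
whether other K\"ahler manifolds are equally rigid.

Call two manifolds an {\it exotic pair} if they are homeomorphic but not
diffeomorphic. Exotic pairs of projective surfaces go back to Donaldson
\cite{8}, and Salvetti \cite{21} found arbitrarily large families among
iterated cyclic covers of the plane. These examples do not propagate by
taking products. Homeomorphic simply connected surfaces are smoothly
h-cobordant, so their products with any closed manifold of positive dimension
are diffeomorphic.

The known results in higher dimensions point towards rigidity. Homeomorphic
closed simply connected smooth $6$-manifolds are diffeomorphic \cite{25}.
Sullivan conjectured that a complete intersection of dimension at least three
is determined up to diffeomorphism by its total degree, Pontryagin classes
and Euler characteristic. Baraglia \cite{2} showed that the $\hat a$-genus
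gives no counterexample. Cases of the conjecture were proved by Kreck and
Traving \cite{18}, Crowley and Nagy \cite{6} and Shen \cite{22}, and a general
proof is given in the recent preprint \cite{26}. To our knowledge the
following questions have remained open.

\proclaim{Problem 1} Is there an exotic pair of compact K\"ahler manifolds of
a given complex dimension $n\ge 3$?
\endproclaim

\proclaim{Problem 2} Can such a pair have the form $X$, $X\#\Sigma$, with
$\Sigma$ a homotopy sphere?
\endproclaim

\proclaim{Problem 3} Does Sullivan's classification hold for smooth complete
intersections in weighted projective spaces?
\endproclaim

We answer Problem 1 positively for every $n$, Problem 2 positively, and
Problem 3 negatively. Two ideas are taken from \cite{12}, although none of the
theorems of that paper is used. The first is that the splitting of a suspended
torus reduces a homotopy question to a class supported in a disc. We apply it
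to the classifying space of a torus. The second is to detect the resulting
smooth structure by evaluating the $\hat a$-genus on all spin structures.

Our examples are branched covers. Projective manifolds are connected, and
their dimension is the complex one. Let $Y$ be such a manifold and $p$ a prime.
Denote by $\Cal C_p(Y)$ the free abelian group on symbols $(l,L)$, where
$l\ge 2$ is prime to $p$ and $L$ is a very ample line bundle on $Y$. An element
is {\it effective} if its coefficients are non-negative, and
$\alpha\ge\alpha_0$ means that $\alpha-\alpha_0$ is effective. For effective
$\alpha=\sum_i(l_i,L_i)$ choose general sections $s_i$ of $L_i^{l_i}$ and put
$$X(\alpha)=\{(v_i)\in\tsize\bigoplus_iL_i : v_i^{l_i}=s_i
\text{ for all } i\},\qquad f:X(\alpha)\to Y.$$
We use three homomorphisms on $\Cal C_p(Y)$:
$$\deg(l,L)=l\in\Bbb Q^{\times},\qquad W(l,L)=L^l-L\in K(Y),\qquad
\gamma(l,L)\in[Y,G/O]_{(p)}.$$
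The last one is the class of the power map $L\to L^l$ (see 2.1). The first
result is a homotopy-theoretic condition under which a change of the cover
amounts to a change of smooth structure.

\proclaim{Theorem 1} Let $Y$ be a projective manifold of odd dimension
$n\ge 3$ with virtually abelian fundamental group. Let $\beta\in\Cal C_p(Y)$
satisfy $\deg\beta=1$ and $\ch W(\beta)=0$, and let $\gamma(\beta)$ be the
image of an element $u\in[Y,Top/O]$ of $p$-power order. Then there are an
integer $e>0$ prime to $p$ and an effective $\alpha_0$ with the following
property. For every $\alpha\ge\alpha_0$ the element $\alpha+e\beta$ is
effective, and $X(\alpha+e\beta)$ is diffeomorphic to $X(\alpha)$ with its
smooth structure changed by $f^*(eu)$.
\endproclaim

Remark. The group $[Y,Top/O]$ is finite, so $u$ exists exactly when
$\gamma(\beta)$ vanishes in $[Y,G/Top]_{(p)}$.

Next we choose $\beta$ so that $u$ is supported in a disc, and compute the
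$\hat a$-genus.

\proclaim{Theorem 2} Let $n=4k+1\ge5$, and let $Y$ be $\CP^n$ or a product of
$n$ elliptic curves. There are covers $X=X(\alpha)$ and $X'=X(\alpha')$ of $Y$,
spin and with ample canonical bundles, such that
\roster
\item "(i)" $\deg\alpha=\deg\alpha'$ and $W(\alpha)=W(\alpha')$;
\item "(ii)" $X'$ is diffeomorphic to $X\#\Sigma$ for a homotopy sphere $\Sigma$;
\item "(iii)" $\hat a(X)=0$ and $\hat a(X')\ne0$ for all spin structures.
\endroster
\endproclaim

For $Y=\CP^n$ both covers are simply connected smooth complete intersections in
weighted projective spaces $\Bbb P(1,\dots,1,k_1,\dots,k_r)$. By (i) and
Lemma 1 they have the same total degree and the same Chern classes, as
multiples of powers of the hyperplane class. By (iii) they are not
diffeomorphic. This answers Problems 2 and 3. Moreover, $X$ carries a metric of
positive scalar curvature \cite{23}, while $X'$ does not \cite{14}.

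Classes $u$ which are not supported in a disc give the main result.

\proclaim{Theorem 3} \roster
\item "(i)" For every $n\ge3$ there is an exotic pair of projective manifolds
of dimension $n$.
\item "(ii)" For every $n\ge5$ and $k\ge1$ there are $k+1$ simply connected
projective manifolds of dimension $n$ which are homeomorphic and pairwise
non-diffeomorphic. They are distinguished by the divisibility of the integral
Pontryagin class $p_2$.
\endroster
\endproclaim

The topology behind (i) is the Rokhlin phenomenon used by Kreck in \cite{17}.
Behind (ii) is Milnor's observation \cite{20} that the $7$-torsion of $p_2$ is
not a topological invariant. What is new is that all the smooth structures
involved are projective.

Theorem 1 is proved in Sections 2 and 3. In Section 4 we construct the elements
$\beta$ and compute their effect in real K-theory. Section 5 deduces Theorems 2
and 3.

\head 2. Preparations for the proof of Theorem 1
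\endhead

\subhead 2.1 Normal maps
\endsubhead
We use normal maps of arbitrary degree, as in \cite{13}. Their application to
power maps of line bundles follows Crowley and Nagy \cite{6}. For the standard
facts on $G/O$, $G/Top$ and $Top/O$ see \cite{15}, \cite{19}. These are
infinite loop spaces under Whitney sum.

A {\it normal map} over a connected complex $Y$ is a pair $\Phi=(W,\phi)$. Here
$W$ is an oriented virtual real bundle of rank zero, and $\phi\in\pi^0(Y^{-W})$
is a stable cohomotopy class of the Thom spectrum. The {\it degree} of $\Phi$ is
the restriction of $\phi$ to a point. A proper fiberwise map $V\to V'$ of
oriented vector bundles of equal rank gives a normal map with $W=V'-V$. Normal
maps are multiplied by Whitney sum and smash product.

The isomorphism classes of degree one form the group $[Y,G/O]$. If the degree
$d$ is prime to $p$, then $\phi/d$ is a $p$-local fiber homotopy trivialization
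of $W$, so $\Phi$ has a class in $[Y,(G/O)_{(p)}]$. For finite $Y$ this group is
$[Y,G/O]_{(p)}$.

Let $\Phi(l,L)$ be the normal map of $L\to L^l$, $v\mapsto v^l$. It has degree
$l$, and its class is $\gamma(l,L)$. For effective $\alpha$ let $\Phi(\alpha)$
be the corresponding product.

Suppose that $Y$ is a closed oriented manifold with stable normal bundle
$\nu_Y$. Atiyah duality and transversality identify $\pi^0(Y^{-W})$ with the
bordism group of maps $f:X\to Y$, where $\dim X=\dim Y$, together with an
isomorphism $\nu_X\cong f^*(\nu_Y+W)$. The manifold $X$ is the transverse zero
set of a map $V\to V'$. We say that $f$ {\it represents} $\Phi$. Taking zero
sets in two stages gives a product rule: if $f$ represents $\Phi$ and
$X_1\to X$ represents $f^*\Psi$, then $X_1\to Y$ represents $\Phi\Psi$.

In real dimension at least five, a class $v\in[X,Top/O]$ determines a new smooth
structure $X_v$ on $X$. With the appropriate sign convention, the identity
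$X_v\to X$ represents the image $\eta(v)\in[X,G/O]$. Hence, for
$u\in[Y,Top/O]$,
$$X_{f^*u}\to Y\quad\text{represents}\quad\Phi\cdot\eta(u).\tag1$$

\subhead 2.2 Topology of the covers
\endsubhead
We need the following Lefschetz theorem \cite{11, Part II, 1.2}. Let $U$ be a
smooth connected variety of dimension $m$, let $U\to\CP^N$ be a morphism with
finite fibers, and let $Z$ be the preimage of a general linear subspace of
codimension $c$. Then the pair $(U,Z)$ is $(m-c)$-connected.

\proclaim{Lemma 1} Let $Y$ be a projective manifold of dimension $n\ge3$, let
$\alpha$ be effective and $X=X(\alpha)$.
\roster
\item "(i)" $X$ is smooth and projective, $f$ represents $\Phi(\alpha)$, and
$TX=f^*(TY-W(\alpha))$ in $K(X)$.
\item "(ii)" The map $f$ is $n$-connected.
\item "(iii)" If $n$ is odd and $\alpha\ge(M,A)$, then $X$ has at least
$\lfloor M/6\rfloor$ connected summands $S^n\times S^n$.
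\endroster
\endproclaim

\demo{Proof} (i) By Bertini's theorem the divisors of the $s_i$ are smooth and
cross normally. Therefore the map $(v_i)\mapsto(v_i^{l_i}-s_i)$ is transverse to
zero. It is properly fiber homotopic to the power map, and its zero set $X$ is
finite over $Y$. This gives (i). The admissible tuples $(s_i)$ form a connected
set, so the diffeomorphism type of $X$ and the homotopy class of $f$ do not
depend on the choice.

(ii) The map $f$ is a composite of cyclic covers $X_i\to X_{i-1}$. Let $U$ be
the total space of $L_i$ over $X_{i-1}$. The section $v_i^{l_i}$ and the sections
of $L_i^{l_i}$ over $Y$ define a morphism from $U$ to a projective space with
finite fibers. The preimage of a general hyperplane is $X_i$. Since $U$ has
dimension $n+1$ and retracts to $X_{i-1}$ by a deformation, $X_i\to X_{i-1}$ is
$n$-connected.

(iii) Choose a point of $Y$ outside the other branch divisors, and a section of
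$A^M$ with an ordinary double point there. The resulting cover has a singularity
$v^M=x_1^2+\dots+x_n^2$. The cover given by a nearby general section contains its
Milnor fiber, which is the plumbing of a chain of $M-1$ tangent disc bundles of
$S^n$.

Take five consecutive spheres of the chain and omit the middle one. The boundary
connected sum of neighborhoods of the two remaining pairs is a handlebody with
unimodular intersection form. Since $n$ is odd, $TS^n$ has order at most two in
$\pi_{n-1}SO(n)$. So the normal bundles of embedded spheres are either all
trivial or define a quadratic form of Arf invariant $1+1=0$. By Wall's
classification \cite{24}, the handlebody is $(S^n\times S^n)\#(S^n\times S^n)$
minus a disc. There are $\lfloor M/6\rfloor$ disjoint such handlebodies.
\hfill$\square$
\enddemo

\subhead 2.3 Removing the other primes
\endsubhead
A highly divisible degree kills torsion in bordism. This idea is due to Kreck
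and Traving \cite{18}, and an elementary version is enough here.

\proclaim{Lemma 2} Let $Y$ be a finite connected complex of dimension $2n$. Let
$\Phi,\Phi'$ be normal maps over $Y$ with isomorphic bundles, the same degree
prime to $p$, and the same class in $[Y,G/O]_{(p)}$. Let $\Psi$ be a normal map
whose degree $M$ annihilates $\pi_j^s[1/p]$ for $0<j\le2n$. Then
$\Phi\Psi^{2n}\cong\Phi'\Psi^{2n}$.
\endproclaim

\demo{Proof} Identify the two bundles with $W$. Equality of the classes means
that $\phi'=J(g)\phi$ in $\pi^0(Y^{-W})_{(p)}$ for some $g\in[Y,SO]_{(p)}$. The
group $[Y,SG]_{(p)}$ is a finite $p$-group, so $[Y,SO]$ and $[Y,SO]_{(p)}$ have
the same image in it. After changing the identification, we may thus assume that
$\delta=\phi'-\phi$ vanishes $p$-locally.

Now invert $p$, and let $\psi$ be the cohomotopy class of $\Psi$. We show that
$\delta\psi^j$ vanishes over the $j$-skeleton. For $j=0$ this is the equality of
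degrees. If $\delta\psi^{j-1}$ vanishes over the $(j-1)$-skeleton, then over the
$j$-skeleton it comes from a cellular cochain with values in $\pi_j^s[1/p]$.
Multiplication by $\psi$ multiplies this cochain by $M$, and so kills it. Hence
$\delta\psi^{2n}$ vanishes both at $p$ and away from $p$.
\hfill$\square$
\enddemo

\subhead 2.4 From bordism to diffeomorphism
\endsubhead

\proclaim{Lemma 3} Let $n\ge3$ and let $\xi$ be a stable bundle over a finite
connected complex $Y$ with virtually abelian fundamental group. There is a
number $g$ with the following property. Let $X,X'$ be closed $2n$-manifolds with
$n$-connected maps to $Y$ which are normally bordant over $(Y,\xi)$. If
$\chi(X)=\chi(X')$ and $X'$ has $g$ connected summands $S^n\times S^n$, then $X$
and $X'$ are diffeomorphic. The number $g$ depends only on $n$ and $\pi_1(Y)$.
\endproclaim

\demo{Proof} Pass to the Moore--Postnikov factorization of $\xi:Y\to BO$. The
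manifolds then have the same normal $(n-1)$-type and bordant normal
$(n-1)$-smoothings. By Kreck \cite{18, Theorem C}, they become diffeomorphic
after adding copies of $S^n\times S^n$. The cancellation theorem of Crowley and
Sixt \cite{7, Theorem 1.1} applies to stably diffeomorphic $2n$-manifolds,
$n\ge3$, with equal Euler characteristics and polycyclic-by-finite fundamental
group. It says that they are diffeomorphic if one of them has enough summands
$S^n\times S^n$, with a bound given by the Hirsch length of the group.
\hfill$\square$
\enddemo

\head 3. Proof of Theorem 1
\endhead

The real bundles underlying $W(\beta)$ and $\eta(u)$ agree $p$-locally. Their
difference in $\widetilde{KO}(Y)$ therefore has finite order $e$ prime to $p$.
Write $e\beta=\beta^+-\beta^-$ with $\beta^{\pm}$ effective. The normal maps
$$\Phi(\beta^+)\qquad\text{and}\qquad\Phi(\beta^-)\cdot\eta(eu)$$
have isomorphic bundles, the same degree and the same $p$-local class.

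Choose a very ample line bundle $A$. Choose $M\ge2$ prime to $p$ which
annihilates $\pi_j^s[1/p]$ for $0<j\le2n$ and satisfies $M\ge6g$, with $g$ as in
Lemma 3. Put
$$\alpha_0=\beta^-+2n\,(M,A).$$
If $\alpha\ge\alpha_0$, then $\alpha+e\beta\ge\beta^++2n\,(M,A)$, and Lemma 2
gives
$$\Phi(\alpha+e\beta)\cong\Phi(\alpha)\cdot\eta(eu).$$
By (1) and Lemma 1, the manifolds $X(\alpha+e\beta)$ and $X(\alpha)_{f^*(eu)}$
are normally bordant over $Y$, and their maps to $Y$ are $n$-connected. The first
has $g$ summands $S^n\times S^n$. Finally,
$$\chi(X(\alpha))=\deg\alpha\cdot\langle c_n(TY-W(\alpha)),[Y]\rangle.$$
This number is unchanged when $e\beta$ is added to $\alpha$, because
$\deg\beta=1$ and $\ch W(\beta)=0$. Lemma 3 now gives the diffeomorphism.
\hfill$\square$

\head 4. Alternating sums and the $\hat a$-genus
\endhead

A closed spin manifold $X$ of real dimension $m$ has a fundamental class
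$[X]\in KO_m(X)$. Its image in $KO_m(pt)$ is the $\hat a$-genus. For
$m\equiv2\pmod 8$ this group is $\Bbb Z_2$.

For odd $l$ consider the real bundle of rank $l$
$$\rho(l,L)=1+(L+L^2+\dots+L^{(l-1)/2})_{\Bbb R}.$$
This is Bott's cannibalistic class, whose relation to power maps is due to Adams
\cite{1}. It extends to a homomorphism $\rho$ from $\Cal C_2(Y)$ to the units of
$KO(Y)_{(2)}$.

\proclaim{Proposition 1} Let $Y$ be a spin projective manifold of dimension
$n\ge3$ and let $\alpha\in\Cal C_2(Y)$ be effective. The spin structures of
$X=X(\alpha)$ correspond bijectively to those of $Y$, and for corresponding
structures
$$f_*[X]=\rho(\alpha)\cap[Y]\in KO_{2n}(Y).$$
\endproclaim

\demo{Proof} For odd $l$ the bundle $L^l-L$ has a canonical spin structure,
pulled back from $\CP^\infty$. So a spin structure on $Y$ induces one on $X$. All
arise exactly once in this way, since $f$ is an isomorphism on $H^1(-;\Bbb Z_2)$.

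The Thom isomorphism turns the cohomotopy class of $\Phi(\alpha)$ into an element
of $KO(Y)$, which is Poincar\'e dual to $f_*[X]$. This element is multiplicative
in $\alpha$. For the universal power map over $\CP^\infty$ its complexification
is the quotient of Euler classes
$$(L^{l/2}-L^{-l/2})/(L^{1/2}-L^{-1/2}).$$
Complexification is injective on $KO(\CP^\infty)$, so the element is $\rho(l,L)$.
\hfill$\square$
\enddemo

We come to the elements $\beta$. Let $L_1,\dots,L_m$ be algebraic line bundles on
$Y$, with $m\ge1$. For $I\subset\{1,\dots,m\}$ put $L_I=\bigotimes_{j\in I}L_j$.

\definition{Definition} Choose $A$ such that all $A\otimes L_I$ are very ample,
and set
$$\Delta_l(L_1,\dots,L_m)=\sum_I(-1)^{m-|I|}\,(l,A\otimes L_I).$$
\enddefinition

Clearly $\deg\Delta_l=1$. The classes $W$, $\gamma$ and $\rho$ make sense for
arbitrary topological line bundles. In particular, they are defined for the
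universal sum $\Delta_l$ over $P_m=(\CP^\infty)^{m+1}$, the space classifying
$A,L_1,\dots,L_m$. Let
$$Q_m=\CP^\infty_+\wedge(\CP^\infty)^{\wedge m}$$
be the quotient of $P_m$ by the union of the $m$ faces on which some $L_j$ is
trivial. The next lemma is our counterpart of Lemmas 2 and 3 of \cite{12}.

\proclaim{Lemma 4} The universal classes $W(\Delta_l)$, $\gamma(\Delta_l)$ and,
for $p=2$, $\rho(\Delta_l)-1$ are pulled back from unique classes on $Q_m$.
\endproclaim

\demo{Proof} On the face where $L_j$ is trivial, the terms indexed by $I$ and
$I\cup\{j\}$ cancel. So the classes vanish on each face. Stably
$\CP^\infty_+\simeq S^0\vee\CP^\infty$. Hence $(P_m)_+$ is stably a wedge of
summands indexed by the subsets of $\{1,\dots,m\}$. The full set gives $Q_m$, and
the inclusion of every other summand factors through a face. Since our classes
lie in cohomology theories, the lemma follows.
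\hfill$\square$
\enddemo

The space $Q_m$ has a bottom cell $S^{2m}$, and its other cells have even
dimensions at least $2m+2$. The restriction of a class to $S^{2m}$ will be called
its {\it bottom value}. Since
$$W(\Delta_l)=(\psi^l-1)\bigl(A\,(L_1-1)\cdots(L_m-1)\bigr),\tag2$$
where $\psi^l$ is the Adams operation, the bottom value of $W(\Delta_l)$ is
$l^m-1$ times a generator of $\tilde K(S^{2m})$.

The classifying map $q:Y\to Q_m$ pulls the generator of $H^{2m}(Q_m)$ back to
$c=c_1(L_1)\cdots c_1(L_m)$. If $m=\dim Y$, then $q$ compresses to a map
$Y\to S^{2m}$ of degree $\langle c,[Y]\rangle$. In that case the three classes are
supported in a disc.

\proclaim{Lemma 5} \roster
\item "(i)" For $m=2$ the bottom value of $\rho(\Delta_3)-1$ generates
$\widetilde{KO}(S^4)_{(2)}$.
\item "(ii)" For $m\equiv1\pmod4$ the bottom value of $\rho(\Delta_l)-1$ in
$\widetilde{KO}(S^{2m})=\Bbb Z_2$ is non-zero for $l=3$ and zero for $l=7$.
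\endroster
\endproclaim

\demo{Proof} With $x=c_1(L)$ and $B_{2j}$ the Bernoulli numbers,
$$\log\frac{\ch\rho(l,L)}{l}=\log\frac{\sinh(lx/2)}{l\sinh(x/2)}
=\sum_{j\ge1}\frac{B_{2j}(l^{2j}-1)}{2j}\cdot\frac{x^{2j}}{(2j)!}.\tag3$$

(i) For $l=3$ the series begins with $x^2/3$. The bottom value therefore has
Chern character $\frac23x_1x_2$, where $x_j=c_1(L_j)$. A generator of
$\widetilde{KO}(S^4)$ has Chern character $2x_1x_2$.

(ii) Work over $\CP^\infty$, with $A$ trivial and every $L_j$ equal to the Hopf
bundle $H$. Put $w=H_{\Bbb R}-2$, so that $KO(\CP^\infty)=\Bbb Z[[w]]$ and
$\ch w=x^2+\cdots$. From (3) and
$$\sum_i(-1)^{m-i}\binom mi e^{ix}=(e^x-1)^m=x^m+\frac m2x^{m+1}+\cdots$$
we obtain
$$\rho(\Delta_l)=1+b_l\,w^{(m+1)/2}+\cdots,\qquad
b_l=\frac{B_{m+1}(l^{m+1}-1)}{m+1}\cdot\frac m2.$$
The $2$-adic valuation of $B_{m+1}$ is $-1$ by von Staudt's theorem, and
$(m+1)/2$ is odd. So $b_l$ has the same valuation as $(l^2-1)/8$. Thus $b_3$ is
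odd and $b_7$ is even.

In $KO(\CP^m)$ the element $w^{(m+1)/2}$ has order exactly two, and higher powers
of $w$ vanish \cite{10}. On $\CP^m$ the class $\rho(\Delta_l)-1$ is the pullback
of its bottom value by a map $\CP^m\to S^{2m}$ of degree one. The case $l=3$ shows
that this bottom value is non-zero and that the pullback is injective. The case
$l=7$ follows.
\hfill$\square$
\enddemo

\head 5. Proofs of Theorems 2 and 3
\endhead

When Theorem 1 is applied with $p=2$, we take $\alpha\ge\alpha_0$ divisible by
the order of the finite group $(KO(Y)/2)^{\times}$. Then
$$\rho(\alpha)\equiv1,\qquad\rho(\alpha+e\beta)\equiv\rho(\beta)^e
\qquad\text{in } KO(Y)/2,\tag4$$
and $e$ is odd.

\subhead Proof of Theorem 2
\endsubhead
Both choices of $Y$ are spin, and $\hat a(Y)=0$ for all spin structures. For
$\CP^n$ this follows from positive scalar curvature \cite{14}. For the torus it
holds because the generator of $KO_1(pt)$ has zero cube.

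Choose $L_1,\dots,L_n$ with intersection number one. On $\CP^n$ take copies of
$\Cal O(1)$, and on the torus take bundles of degree one on the $n$ factors. Then
$q$ compresses to the map $\theta:Y\to S^{2n}$ which collapses the complement of
a disc. Put $p=2$ and
$$\beta=\frac{7^n-1}2\,\Delta_3(L_1,\dots,L_n)
-\frac{3^n-1}2\,\Delta_7(L_1,\dots,L_n).$$
Both coefficients are odd. The bottom values of the bundles cancel, so
$W(\beta)=0$.

By Lemma 4, $\gamma(\beta)=\theta^*z$ with $z\in\pi_{2n}(G/O)_{(2)}$. The bundle
of $z$ is trivial, so $z$ is represented by a framed manifold. Its image in
$\pi_{2n}(G/Top)=\Bbb Z_2$ is the Kervaire invariant, which vanishes in dimensions
$8k+2\ge10$ \cite{4}. Hence $z$ comes from a homotopy sphere
$\Sigma_0\in\pi_{2n}(Top/O)$ of $2$-power order.

Apply Theorem 1 with $u=\theta^*\Sigma_0$. Choose $\alpha$ as in (4) and put
$\alpha'=\alpha+e\beta$. Then (i) holds. Since $\theta f$ has degree
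$\deg\alpha$, (ii) holds with $\Sigma=(e\deg\alpha)\Sigma_0$. The canonical bundle
of a cover is $f^*(K_Y\otimes\bigotimes L^{l-1})$, the product running over its
symbols $(l,L)$. It is ample for both covers if $\alpha$ is large.

Let $\kappa$ generate $\widetilde{KO}(S^{2n})$. Lemma 5 gives
$\rho(\beta)=1+\theta^*\kappa$. By Proposition 1 and (4), for every spin structure,
$$\hat a(X)=\hat a(Y)=0,\qquad
\hat a(X')=\hat a(Y)+\langle\theta^*\kappa,[Y]\rangle.$$
The last term is non-zero, because $\theta$ sends $[Y]$ to a generator of
$\widetilde{KO}_{2n}(S^{2n})$. This proves (iii).
\hfill$\square$

\subhead Proof of Theorem 3 (i)
\endsubhead
Let $E=\Bbb C/\Bbb Z[i]$, and let $D$ be the quotient of $E\times E$ by the free
action of $\Bbb Z_4$ generated by $(x,y)\mapsto(x+\frac14,iy)$. This bielliptic
surface is projective and aspherical, with virtually abelian fundamental group.
It is diffeomorphic to $S^1\times N$, where $N$ is the mapping torus of
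multiplication by $i$ on $E$. In particular, $D$ is parallelizable.

We have $H^2(N)\cong H_1(N)=\Bbb Z\oplus\Bbb Z_2$. Let $t$ be the element of order
two. Its pullback to $D$ is the Chern class of a flat, hence algebraic, line
bundle $T$. Put
$$Y=D\times\CP^1,\qquad p=2,\qquad\beta=\Delta_3(T,\Cal O(1)).$$
Since $t$ is torsion, (2) gives $\ch W(\beta)=0$.

At the prime $2$ the space $G/Top$ is a product of the spaces
$K(\Bbb Z_{(2)},4j)$ and $K(\Bbb Z_2,4j-2)$. By Lemma 4, the image of
$\gamma(\beta)$ in $[Y,G/Top]_{(2)}$ is therefore given by the pullbacks of a class
in $H^4(Q_2;\Bbb Z_{(2)})$ and a class in $H^6(Q_2;\Bbb Z_2)$.

The first class is even, because $\pi_4(G/O)$ has index two in $\pi_4(G/Top)$ by
Rokhlin's theorem. Its pullback vanishes since $2t=0$. The second is the reduction
of an integral class. The pullback of that class is a multiple of $t$ in the
torsion-free group $H^6(Y)$, so it vanishes too. Thus Theorem 1 applies. With
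$\alpha$ as in (4), the threefolds $X=X(\alpha)$ and $X'=X(\alpha+e\beta)$ are
homeomorphic.

To distinguish them, consider the images of their fundamental classes in
$KO_6(D)$. The maps to $D$ classify the universal covers. So a diffeomorphism
would carry one image to the other, for suitable spin structures, by an
automorphism of $KO_6(D)$. We show that the image of $[X]$ is always divisible by
two, and that the image of $[X']$ never is.

Use the splitting $KO(Y)=KO(D)\oplus KO^{-2}(D)$. By Proposition 1, the two images
are Poincar\'e dual to the second components of $\rho(\alpha)$ and
$\rho(\alpha+e\beta)$. The class $y=\rho(\beta)-1$ vanishes on $D\times\{pt\}$, so
it lies in the second summand and $y^2=0$. By (4), the two components are congruent
modulo two to $0$ and to $y$.

Let $N_0$ be a $2$-dimensional spine of $N$ minus a ball, with one vertex. The
complex $N_0\wedge S^2$ has cells only in dimensions $3$ and $4$, apart from the
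base point. Hence
$$\widetilde{KO}(N_0\wedge S^2)\cong H^4(N_0\wedge S^2;\pi_4BO)\cong H^2(N).$$
On $N_0\times S^2$ the map $q$ factors through $N_0\wedge S^2$ and compresses to
$S^4$. By Lemma 5 (i), the restriction of $y$ corresponds to $t$. This is not
divisible by two, so $X$ and $X'$ are not diffeomorphic.

For $n>3$ take $X\times E^{n-3}$ and $X'\times E^{n-3}$, with their maps to the
aspherical manifold $D\times E^{n-3}$. All their spin structures are products.
The cross product with the fundamental class of a torus is split injective in
$KO$-homology. So the same divisibility property distinguishes them.
\hfill$\square$

\medskip
For the second part we need a suitable base. We use the approximation of
classifying spaces by projective manifolds, due to Serre for finite groups and to
Ekedahl \cite{9} for reductive ones.

\proclaim{Lemma 6} For every $k\ge1$ there is a simply connected projective
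manifold $Y$ of dimension five such that $H^8(Y;\Bbb Z_{(7)})$ has torsion subgroup
$\bigoplus_{j=1}^k\Bbb Z/7^j$ and is generated by products of four divisor classes.
\endproclaim

\demo{Proof} Let $\Gamma=\prod_{j=1}^kPGL(7^j,\Bbb C)$, with Lie algebra $\frak g$.
Put $V=\frak g^{\oplus r}$ for large $r$, and let $V^\circ$ consist of the tuples
which span $\frak g$. Its complement has codimension $r-\dim\Gamma+1$. The group
$\Bbb C^*\times\Gamma$ acts freely on $V^\circ$. The corresponding points of
$\Bbb P(V)$ are stable by the Hilbert--Mumford criterion, since every non-trivial
one-parameter subgroup has weights of both signs on $\frak g$.

Thus $U=V^\circ/(\Bbb C^*\times\Gamma)$ is a smooth open subset of the projective
variety $\bar U=\Bbb P(V)/\!/\Gamma$. For large $r$ its complement has codimension
greater than five, and $V^\circ$ is $2$-connected. So $U$ is simply connected and
$$H_2(U)=\pi_1(\Bbb C^*\times\Gamma)=\Bbb Z\oplus\bigoplus_{j=1}^k\Bbb Z/7^j.$$
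The first coordinate is the degree with respect to the divisor class $h$ coming
from $\Cal O(1)$.

Let $R_0$ be the trivial $\Gamma$-bundle on $\CP^1$. For $j\ge1$ let $R_j$ be given
by $\Cal O(1)\oplus\Cal O^{7^j-1}$ in the $j$-th factor and be trivial in the
others. Take a large integer $d$ prime to $7$. The sections of
$(R_j\times_\Gamma V)\otimes\Cal O(d)$ separate points and first jets. By a
dimension count, general sections define disjoint embedded rational curves
$C_0,\dots,C_k\subset U$ of degree $d$. The class $C_j-C_0$ generates $\Bbb Z/7^j$.
So these curves generate $H_2(U;\Bbb Z_{(7)})$.

Cut $\bar U$ down to dimension five by general hypersurfaces of high degree
containing the curves. The intersection $Z$ misses $\bar U\setminus U$. It is
transverse, because the curves are smooth of dimension less than $5/2$ \cite{16}.
The tuples of hypersurfaces with these two properties form a connected Zariski
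open set. Hence $Z$ is isotopic in $U$ to a general complete intersection, and
$(U,Z)$ is $5$-connected by 2.2.

Let $Y$ be the blow-up of $Z$ along the curves, with exceptional divisors $E_j$.
It is simply connected. The group $H^8(Y)\cong H_2(Y)$ is the sum of $H_2(Z)$ and
the free group on the classes $\ell_j$ of lines in fibers of $E_j\to C_j$. We have
$hE_j^3=\pm d\,\ell_j$, and $E_j^4$ equals $\pm C_j$ modulo $\ell_j$. These products
generate the group after localization at $7$.
\hfill$\square$
\enddemo

\subhead Proof of Theorem 3 (ii)
\endsubhead
Take $Y$ from Lemma 6 and $p=7$, and use cohomology with coefficients in
$\Bbb Z_{(7)}$. Fix finitely many quadruples $(L_1,\dots,L_4)$ whose products
$c_1(L_1)\cdots c_1(L_4)$ generate $H^8(Y)$. With one bundle $A$ for all of them,
form the elements
$$\Delta_3(L_1,\dots,L_4)+\Delta_3(L_1^{-1},\dots,L_4^{-1}).$$
For an integral combination $\sigma$ of these elements, let $c(\sigma)\in H^8(Y)$
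be the same combination of the products. We record three facts.
\roster
\item "(a)" $p_1(W(\sigma))=0$ and $p_2(W(\sigma))=\lambda\,c(\sigma)$ for a fixed
unit $\lambda\in\Bbb Z_{(7)}$.
\item "(b)" If $c(\sigma)$ is torsion, then $\ch W(\sigma)=0$.
\item "(c)" If $7c(\sigma)=0$, then $\gamma(\sigma)$ vanishes in $[Y,G/Top]_{(7)}$.
\endroster

Fact (a) follows from Lemma 4. A generator of $\tilde K(S^8)$ has $p_2=\pm12$, so
$\lambda=\pm2\cdot12\cdot(3^4-1)$.

For (b), note that the terms of degree ten in the Chern characters of
$\prod(L_j-1)$ and $\prod(L_j^{-1}-1)$ cancel. By (2), $W(\sigma)$ is obtained by
applying $\psi^3-1$ to a class with Chern character $2e^{c_1(A)}c(\sigma)$, which
is zero rationally.

For (c), use that $Q_4$ is $7$-connected. The image of the universal class
$\gamma(\Delta_3)$ lifts to the $7$-connected cover of $(G/Top)_{(7)}$. Through
dimension ten this cover is $K(\Bbb Z_{(7)},8)$. On $Y$ the lift of $\gamma(\sigma)$
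is therefore $2b\,c(\sigma)$, where $b\in\pi_8(G/Top)_{(7)}$ is the bottom value.
The image of $\pi_8(G/O)$ in $\pi_8(G/Top)=\Bbb Z$ has index $|bP_8|=28$. Hence $7$
divides $b$, and (c) follows.

For $j=1,\dots,k$ choose a combination $\beta_j$ such that $c(\beta_j)$ is an
element of order seven in the summand $\Bbb Z/7^j$. It is divisible by $7^{j-1}$
and not by $7^j$. By (b) and (c), Theorem 1 applies to $\beta_j$. It gives an
integer $e_j$ prime to $7$ and an effective element $\alpha_j$.

By (a) there is also a combination $\sigma$ with $p_2(W(\sigma))\equiv p_2(Y)$
modulo $7^k$. Choose $\alpha$ congruent to $\sigma$ modulo $7^k\Cal C_7(Y)$, with
$\alpha\ge\alpha_j$ for all $j$. The manifolds
$$X_0=X(\alpha),\qquad X_j=X(\alpha+e_j\beta_j)\quad(1\le j\le k)$$
are simply connected and homeomorphic.

The total Pontryagin class of a multiple of $7^k$ in $K(Y)$ is congruent to $1$
modulo $7^k$. So Lemma 1 and (a) give, modulo $7^k$,
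$$p_2(X_0)\equiv0,\qquad p_2(X_j)\equiv-e_j\lambda\,f^*c(\beta_j).$$
The covers have degree prime to $7$, so $f^*$ is split injective. It follows that
$p_2(X_0)$ is divisible by $7^k$, while $p_2(X_j)$ is divisible by $7^{j-1}$ and not
by $7^j$. No two of these manifolds are diffeomorphic.

For $n>5$ multiply by $(\CP^1)^{n-5}$. This factor is simply connected and stably
parallelizable, so the divisibility of $p_2$ is unchanged.
\hfill$\square$

\remark{Remark} By Theorem 3 and the results quoted in the introduction, simply
connected exotic pairs of projective manifolds exist for $n=2$ and $n\ge5$, and do
not exist for $n=1,3$. Our examples in dimension four have infinite fundamental
group, and we have not been able to settle the simply connected case there. Nor
have we determined which homotopy spheres can occur in Problem 2.
\endremark

\Refs\nofrills{References} \widestnumber\key{26}

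\ref\key{1} \by J.F. Adams \paper On the groups $J(X)$ I, II \jour Topology
\vol 2 \yr 1963 \pages 181--195 \moreref \vol 3 \yr 1965 \pages 137--171
\endref

\ref\key{2} \by D. Baraglia \paper The alpha invariant of complete intersections
\paperinfo arXiv:2002.06750
\endref

\ref\key{3} \by C. Benson, C. Gordon \paper K\"ahler and symplectic structures on
nilmanifolds \jour Topology \vol 27 \yr 1988 \pages 513--518
\endref

\ref\key{4} \by E.H. Brown, F.P. Peterson \paper The Kervaire invariant of
$(8k+2)$-manifolds \jour Amer. J. Math. \vol 88 \yr 1966 \pages 815--826
\endref

\ref\key{5} \by F. Catanese \paper Deformation types of real and complex manifolds
\inbook Contemporary Trends in Algebraic Geometry and Algebraic Topology
\publ World Scientific \yr 2002 \pages 195--238
\endref

\ref\key{6} \by D. Crowley, Cs. Nagy \paper The smooth classification of
$4$-dimensional complete intersections \jour Geom. Topol. \vol 29 \yr 2025
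\pages 269--311
\endref

\ref\key{7} \by D. Crowley, J. Sixt \paper Stably diffeomorphic manifolds and
$l_{2q+1}(\Bbb Z[\pi])$ \jour Forum Math. \vol 23 \yr 2011 \pages 483--538
\endref

\ref\key{8} \by S.K. Donaldson \paper Irrationality and the h-cobordism conjecture
\jour J. Differential Geom. \vol 26 \yr 1987 \pages 141--168
\endref

\ref\key{9} \by T. Ekedahl \paper Approximating classifying spaces by smooth
projective varieties \paperinfo arXiv:0905.1538
\endref

\ref\key{10} \by M. Fujii \paper $K_O$-groups of projective spaces
\jour Osaka J. Math. \vol 4 \yr 1967 \pages 141--149
\endref

\ref\key{11} \by M. Goresky, R. MacPherson \book Stratified Morse Theory
\publ Springer \yr 1988
\endref

\ref\key{12} \by B. Hajduk, A. Tralle \paper Diffeomorphisms and almost complex
structures on tori \jour Ann. Global Anal. Geom. \vol 28 \yr 2005 \pages 337--349
\endref

\ref\key{13} \by I. Hambleton, I. Madsen \paper Local surgery obstructions and
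space forms \jour Math. Z. \vol 193 \yr 1986 \pages 191--214
\endref

\ref\key{14} \by N. Hitchin \paper Harmonic spinors \jour Adv. Math. \vol 14
\yr 1974 \pages 1--55
\endref

\ref\key{15} \by R. Kirby, L. Siebenmann \book Foundational Essays on Topological
Manifolds, Smoothings, and Triangulations \publ Princeton Univ. Press \yr 1977
\endref

\ref\key{16} \by S. Kleiman, A. Altman \paper Bertini theorems for hypersurface
sections containing a subscheme \jour Comm. Algebra \vol 7 \yr 1979 \pages 775--790
\endref

\ref\key{17} \by M. Kreck \paper Some closed $4$-manifolds with exotic
differentiable structure \inbook Algebraic Topology, Aarhus 1982, Lecture Notes in
Math. 1051 \publ Springer \yr 1984 \pages 246--262
\endref

\ref\key{18} \by M. Kreck \paper Surgery and duality \jour Ann. of Math. \vol 149
\yr 1999 \pages 707--754
\endref

\ref\key{19} \by I. Madsen, R.J. Milgram \book The Classifying Spaces for Surgery
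and Cobordism of Manifolds \publ Princeton Univ. Press \yr 1979
\endref

\ref\key{20} \by J. Milnor \paper Microbundles I \jour Topology \vol 3, Suppl. 1
\yr 1964 \pages 53--80
\endref

\ref\key{21} \by M. Salvetti \paper On the number of non-equivalent differentiable
structures on $4$-manifolds \jour Manuscripta Math. \vol 63 \yr 1989 \pages 157--171
\endref

\ref\key{22} \by W. Shen \paper The smooth classification of complete intersections
in low dimensions \paperinfo arXiv:2612.04398
\endref

\ref\key{23} \by S. Stolz \paper Simply connected manifolds of positive scalar
curvature \jour Ann. of Math. \vol 136 \yr 1992 \pages 511--540
\endref

\ref\key{24} \by C.T.C. Wall \paper Classification of $(n-1)$-connected
$2n$-manifolds \jour Ann. of Math. \vol 75 \yr 1962 \pages 163--189
\endref

\ref\key{25} \by A.V. Zhubr \paper Closed simply connected six-dimensional
manifolds: proofs of classification theorems \jour St. Petersburg Math. J. \vol 12
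\yr 2001 \pages 605--680
\endref

\ref\key{26} \paper The smooth classification of complex complete intersections
\paperinfo preprint, arXiv:2612.25857
\endref

\endRefs
\enddocument
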